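\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\providecommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}

\title{On the large deviations of diffusions with discontinuous drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
Nondegenerate small noise diffusions are shown to obey a trajectorial large
deviation principle when the drift jumps across an arbitrary subanalytic set.
Junctions of any codimension, tangencies and cusps are allowed. The same
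argument proves that vanishing viscosity approximations converge for convex
Hamilton--Jacobi equations with such discontinuities. For piecewise continuous
drifts, the deviation function is expressed in terms of principal eigenvalues.
Some regularity is necessary: a bounded planar drift is exhibited which is
smooth off one point and for which no large deviation principle holds.
\end{abstract}

\begin{flushleft}
MSC: 60F10, 60H10, 35F21, 03C64

Key words: large deviations; discontinuous statistics; vanishing viscosity;
Lipschitz stratifications

Short title: diffusions with discontinuous drifts
\end{flushleft}

\section{Introduction}

Small noise diffusions with discontinuous drifts were considered by Korostelev
and Leonov \cite{KL}, Bou\'e et al.\ \cite{BDE} and Chiang and Sheu \cite{CS}.
The process takes values in $\R^d$ and solves the equation
\begin{equation}\label{sde}
 dX^\eps(t)=b(X^\eps(t))\,dt+\sqrt\eps\,\sigma(X^\eps(t))\,dW(t)\,,
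\end{equation}
with $W$ a standard Wiener process. Throughout, $b$ is bounded and Borel, and
$a=\sigma\sigma^T$ is bounded, uniformly continuous and uniformly positive
definite. Hence, \eqref{sde} has a weak solution, which is unique in law and
strong Markov, see Stroock and Varadhan \cite{SV}. Discontinuities arise, for
instance, when the drift is switched according to the signs of several
functions of the state or according to the ranking of its coordinates.

The three papers cited extend the large deviation principle (LDP) of Freidlin
and Wentzell \cite{FW} to drifts that jump across a single hyperplane or
smooth hypersurface. On the line, more general coefficients are treated in
Kulik and Sobolieva \cite{KS}. Much less is known when several surfaces of
discontinuity meet. Apart from special cases, such as monotone drifts, one has
the upper bound of Dupuis et al.\ \cite{DEW}, which need not be tight. For
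lattice processes of queueing type, Dupuis and Ellis \cite{DE} obtained an LDP
by subadditivity, and Ignatiouk-Robert \cite{Ign} expressed the deviation
function through convergence parameters. Their arguments rely on the regions of
homogeneity being cones. Whether \eqref{sde} obeys an LDP appears to have been
open even for a general drift that is constant on the cells of a polyhedral
partition.

The problem has an analytic counterpart. One asks if the solutions of
\begin{equation}\label{hj}
 \partial_tu^\eps-\frac\eps2\,a(x):D^2u^\eps+H(x,\nabla u^\eps)=0\,,\qquad
 u^\eps(0,\cdot)=g\,,
\end{equation}
converge as $\eps\to0$ when $H(x,p)$ is convex in $p$ and discontinuous in
$x$. (The colon denotes the trace of the product.) For a discontinuity along a
hyperplane, convergence was proved by Barles et al.\ \cite{BBCI} and by Lions
and Souganidis \cite{LS}, the latter without convexity. The monograph of Barles
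and Chasseigne \cite{BC} develops a theory of first order equations with
discontinuities of all codimensions. It seems that no convergence theorem for
\eqref{hj} has been available in that generality.

Both questions are answered here in the affirmative, for the following class of
coefficients. A subset of a Euclidean space is called \emph{definable} if it is
globally subanalytic, see van den Dries and Miller \cite{DM}. Semialgebraic
sets are definable, and so are the subsets of a closed cube that are given by
finitely many inequalities between functions analytic near the cube. A Borel
map $F$ from $\R^d$ to a metric space is called \emph{tame} if, for every
$x_0\in\R^d$ and $\eta>0$, there exist a $C^1$ diffeomorphism $\Phi$ of a
neighbourhood of $x_0$ onto an open subset of $\R^d$ and a finite partition of
$\R^d$ into definable sets $A_i$ such that the oscillation of $F$ on each
$\Phi^{-1}(A_i)$ is at most $\eta$. A Hamiltonian $H$ is called tame if, for
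every $M$, the map $x\mapsto H(x,\cdot)$ is tame for the uniform norm on
$\{\abs p\le M\}$. For example, a drift is tame if it is selected from finitely
many continuous vector fields by the signs of finitely many real analytic
functions, no transversality being required. Piecewise continuous drifts are
also tame when the partition is locally $C^1$ diffeomorphic to a polyhedral
one, and so are fields like $x/\abs x$.

The approach has parallels in Puhalskii \cite{Puh}, which treats a loss
network whose transition rates vanish at the boundary. There, a subsequential
large deviation (LD) limit is shown to have a Markov property, so that it can
be identified piece by piece. On each piece the trajectory is displaced
slightly, to a position where identification is possible, and the cost of the
displacement is controlled by an a priori bound on the momenta. Here the
Markov property is obtained in the same way, while localisation and
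displacement are carried out for subsolutions of \eqref{hj}, which are dual to
trajectories. The displacement straightens the set of discontinuities in one
direction and thereby lowers the dimension. Two further ingredients are needed.
The displacements are supplied by Mostowski's Lipschitz stratifications. They
do not exist near finitely many points, where all scales between $\eps$ and $1$
may contribute. Those scales are handled one at a time, with the help of the
fact that a definable set cannot tell one sequence $\eps_n\downarrow0$ from
another.

Section \ref{s:ldp} contains the two convergence theorems and their proofs. In
Section \ref{s:local}, the deviation function is computed and the
counterexample is given. The a priori bounds are proved in the appendix.

\section{The trajectorial LDP}\label{s:ldp}

All LDPs are for rate $1/\eps$, and deviation functions have compact lower
level sets. The open ball of radius $r$ about $x$ is denoted by $B(x,r)$, the
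space of bounded functions with two bounded continuous derivatives by $C_b^2$,
and $V\Subset U$ means that $V$ is open with compact closure in $U$. Positive
constants $c$ and $C$ may change from line to line.

\begin{theorem}\label{t:ldp}
Let $b$ be tame. There exists a Borel function $L:\R^d\times\R^d\to\R_+$ with
the following property. If $X^\eps(0)=x^\eps\to x$ as $\eps\to0$ and $T>0$,
then the $X^\eps$ obey an LDP in $C([0,T],\R^d)$ with deviation function
\begin{equation*}
 I_x(\varphi)=\int_0^TL(\varphi(t),\dot\varphi(t))\,dt
\end{equation*}
for absolutely continuous $\varphi$ with $\varphi(0)=x$, and
$I_x(\varphi)=\infty$ for all other $\varphi$.
\end{theorem}

\begin{theorem}\label{t:hj}
Let $H$ be tame, convex in $p$ and Lipschitz in $p$ uniformly over $x$, with
$c\abs p-C\le H(x,p)\le C(1+\abs p)$. Then, for every $g\in C_b^2$, the
solutions $u^\eps$ of \eqref{hj} converge locally uniformly on
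$\R_+\times\R^d$ as $\eps\to0$.
\end{theorem}

\begin{remark}
The solution of \eqref{hj} is understood as the unique one that belongs to
$W^{1,2}_{q,\mathrm{loc}}$ for all $q<\infty$ and is bounded, along with its
gradient, on bounded time intervals. The linear theory that yields it, and the
maximum principle for such functions, can be found in Lieberman
\cite[Chapter VII]{Lie}. As $g\mapsto u^\eps$ does not increase uniform
distances, Theorem \ref{t:hj} extends to bounded uniformly continuous $g$.
\end{remark}

\begin{remark}
No claim is made for discontinuous or degenerate $a$, or for nonconvex $H$.
\end{remark}

The proof runs as follows. Theorem \ref{t:ldp} is deduced from Theorem
\ref{t:hj} by the logarithmic transformation, cf.\ Feng and Kurtz \cite{FK}.
For Theorem \ref{t:hj}, it is shown that a function which can be approximated
by subsolutions along a subsequence can be so approximated along the entire
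sequence. The maximum principle then places every limit point of $u^\eps$ below
every other one. The core of the argument is Lemma \ref{l:main}, which concerns
stationary equations with piecewise constant coefficients.

By a \emph{system} is meant a collection of positive numbers $\nu_n\to0$, a
bounded matrix function $a$, Borel Hamiltonians $H_n(x,p)$ and a function
$h_0(p)$. The functions $H_n(x,\cdot)$ and $h_0$ are required to be convex and
$\Gamma$--Lipschitz, for some $\Gamma$, with $h_0(p)\to\infty$ as
$\abs p\to\infty$. An \emph{$(n,\lambda)$--subsolution} on an open set $V$ is a
function $f\in C^2(V)$ such that
\begin{equation*}
 h_0(\nabla f)\le\lambda\quad\text{and}\quad
 -\nu_n\,a:D^2f+H_n(x,\nabla f)\le\lambda\quad\text{a.e.\ on }V\,.
\end{equation*}
The number $\lambda$ is referred to as the level. The first inequality serves
to keep the gradients bounded.

For an infinite set $N\subset\N$ and an open set $U$, let $\cS_N(U,\lambda)$
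denote the set of continuous functions $f$ on $U$ with this property: for all
$V\Subset U$ and $\eta>0$ and for all large $n\in N$, there exists an
$(n,\lambda+\eta)$--subsolution on $V$ which is within $\eta$ of $f$.
Equivalently, on each $V\Subset U$, $f$ is a uniform limit along $N$ of
$(n,\lambda+o(1))$--subsolutions. This set is closed under locally uniform
convergence.

The first lemma allows membership of $\cS_N(U,\lambda)$ to be checked
piecewise. The exponential smoothing of a minimum in its proof is used for
subsolutions in Dupuis and Wang \cite{DW}.

\begin{lemma}\label{l:piece}
Let $f$ be continuous on $U$. Suppose that, for every $x\in U$ and $\eta>0$,
there exists $r\in(0,1)$ with $B(x,r)\subset U$ such that, for all large
$n\in N$, some $(n,\lambda+\eta)$--subsolution on $B(x,r)$ is within $\eta r$
of $f$. Then $f\in\cS_N(U,\lambda)$.
\end{lemma}

\begin{proof}
Fix $V\Subset U$ and $\eta$. Choose finitely many balls $B(x_k,r_k)$ as in the
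hypothesis so that the $B(x_k,r_k/4)$ cover $V$. Let $g_k$, which depend on
$n$, be the associated subsolutions and let
\begin{equation*}
 \tilde g_k(x)=g_k(x)+\eta r_k\bigl(16\abs{x-x_k}^2/r_k^2-3\bigr)\,.
\end{equation*}
These are subsolutions of level $\lambda+(1+32\Gamma)\eta+o(1)$, with uniformly
bounded gradients. Also, $\tilde g_k\ge f-4\eta$ on $B(x_k,r_k)$,
$\tilde g_k\le f-\eta r_k$ on $B(x_k,r_k/4)$, and $\tilde g_k\ge f$ off
$B(x_k,r_k/2)$. Take smooth $\chi_k$ with values in $[0,1]$ which equal $1$ on
$B(x_k,r_k/2)$ and have compact supports in $B(x_k,r_k)$. With
$\delta=\sqrt{\nu_n}$, define on $V$
\begin{equation*}
 F=-\delta\ln\sum_k\chi_ke^{-\tilde g_k/\delta}\,,\qquad
 \theta_k=\chi_ke^{(F-\tilde g_k)/\delta}\,.
\end{equation*}
Then $\sum_k\theta_k=1$ and $f-4\eta-o(1)\le F\le f-\eta\min_kr_k$. Where a
derivative of $\chi_k$ is nonzero, $e^{(F-\tilde g_k)/\delta}\le
e^{-c/\delta}$. Therefore, uniformly on $V$,
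\begin{equation*}
 \nabla F=\sum_k\theta_k\nabla\tilde g_k+o(1)\,,\qquad
 \nu_nD^2F=\sum_k\theta_k\nu_nD^2\tilde g_k+O(\nu_n/\delta)\,.
\end{equation*}
By convexity, $F$ is a subsolution of level $\lambda+(1+32\Gamma)\eta+o(1)$. As
$\eta$ is arbitrary, the lemma follows.
\end{proof}

Given convex $\Gamma$--Lipschitz functions $h_1,\ldots,h_m$, a \emph{step
Hamiltonian} is a Borel function $H$ with $H(x,\cdot)\in\{h_1,\ldots,h_m\}$ for
all $x$. A closed set $Z$ is a \emph{jump set} for $H$ if $x\mapsto H(x,\cdot)$
is locally constant off $Z$. The set $Z$ is \emph{$Q$--thin} if, for all
$\rho,\delta>0$, its $\delta\rho$--neighbourhood meets each ball of radius
$\rho$ in a set of volume at most $Q\delta\rho^d$. The next lemma says that
small displacements are cheap, whatever the viscosity.

\begin{lemma}\label{l:move}
Given $\eta$, $M$, $Q$, $\Gamma$ and $h_1,\ldots,h_m$, there exists
$\kappa\in(0,1/8)$ such that the following holds for all $\nu>0$, all
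$\lambda$, all convex $\Gamma$--Lipschitz $h_0$ and all open $V$. Suppose that
\begin{enumerate}
\item $\Phi:\R^d\to\R^d$ satisfies $\Lip(\Phi-\id)\le\kappa$, and
$\abs{a-I}\le\kappa$ on $V$;
\item $H$ and $H'$ are step Hamiltonians, $H$ has a $Q$--thin jump set $Z$, and
$H'(x,\cdot)=H(\Phi(x),\cdot)$ for almost all $x\in V$ with
$\dist(\Phi(x),Z)>\kappa\nu$;
\item on the $\nu$--neighbourhood of $\Phi(V)$, $f$ is locally Lipschitz,
$\abs{\nabla f}\le M$, $h_0(\nabla f)\le\lambda$, and
$-\nu\Delta f+H(\cdot,\nabla f)\le\lambda+\xi$ in the sense of distributions,
where $\xi\ge0$ has average at most $\kappa$ over each ball of radius $\nu$.
\end{enumerate}
Then there exists $f'\in C^2(V)$ such that $\abs{f'-f\circ\Phi}\le\eta\nu$ and,
a.e.\ on $V$,
\begin{equation*}
 h_0(\nabla f')\le\lambda+\eta\,,\qquad
 -\nu\,a:D^2f'+H'(x,\nabla f')\le\lambda+\eta\,.
\end{equation*}
\end{lemma}

\begin{proof}
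On passing to $f(\nu x)/\nu$, one may take $\nu=1$. Let $\kappa<\delta<1/4$ and
let $\varrho_\delta$ be a radial mollifier supported in $B(0,\delta)$.
Constants $C_\delta$ may depend on $\delta$ but not on $\kappa$. The function
$f_1=f*\varrho_\delta$ has derivatives of orders one to three bounded by
$C_\delta$, and
\begin{equation*}
 h_0(\nabla f_1)\le\lambda\,,\qquad
 -\Delta f_1+H(\cdot,\nabla f)*\varrho_\delta\le\lambda+C_\delta\kappa\,.
\end{equation*}
If $\dist(y,Z)>\delta$, Jensen's inequality bounds the latter convolution at
$y$ from below by $H(y,\nabla f_1(y))$. At any $y$, it is at least
$h_i(\nabla f_1(y))-C_1$ for every $i\ge1$, where
$C_1=2\max_{i\ge1,\,\abs p\le M}\abs{h_i(p)}$. So, with
$E=\{x:\dist(\Phi(x),Z)\le\delta\}$ and $y=\Phi(x)$, for almost all $x\in V$,
\begin{equation}\label{e:moll}
 -\Delta f_1(y)+H'(x,\nabla f_1(y))\le
 \lambda+C_\delta\kappa+C_1\mathbf 1_E(x)\,.
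\end{equation}
The map $\Phi_1=\Phi*\varrho_1$ satisfies
$\abs{\Phi_1-\Phi}\le\kappa$ and
$\abs{D\Phi_1-I}+\abs{D^2\Phi_1}\le C\kappa$. Hence, the first two derivatives
of $f_2=f_1\circ\Phi_1$ at $x$ differ from those of $f_1$ at $y$ by at most
$C_\delta\kappa$.

It remains to remove the indicator from \eqref{e:moll}. Let
$\zeta=C_1\mathbf 1_{E'}*\varrho_\delta$, with $E'$ the
$\delta$--neighbourhood of $E$. Then $C_1\mathbf 1_E\le\zeta\le C_1$, and the
support of $\zeta$ meets each unit ball in a set of volume at most $CQ\delta$.
Let $w=(1-\Delta)^{-1}\zeta$. The kernel of this operator and its gradient are
locally in $L^{(d+1)/d}$ and decay exponentially. By H\"older's inequality,
\begin{equation}\label{e:corr}
 \abs w+\abs{\nabla w}\le C\delta^{1/(d+1)}\,.
\end{equation}
Besides, $\abs{D^2w}\le C_\delta$ and $\Delta w=w-\zeta$. Thus, $f'=f_2-w$
satisfies the three required inequalities with
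$C\delta^{1/(d+1)}+C_\delta\kappa$ in place of $\eta$. One chooses $\delta$
first and $\kappa$ afterwards.
\end{proof}

The following facts about definable sets are used, see \cite{DM}. A set
described by a first order formula in terms of definable sets is definable. A
definable subset of $\R$ is a finite union of points and intervals. The
boundary of a definable set has empty interior, and a definable set with empty
interior has volume zero. The members of a definable family, i.e., the fibres
$Z_s$ of a definable set $Z\subset\R^k\times\R^d$, have a bounded number of
connected components.

\begin{lemma}\label{l:geom}
Let $(Z_s)$ be a definable family of closed subsets of $\R^d$ with empty
interiors.
\begin{enumerate}
\item The $Z_s$ are $Q$--thin, with $Q$ independent of $s$.
\item Suppose that the $Z_s$ lie in a fixed ball and that each has an isolated
point. Then there exist a constant $C_0$ and definable families of closed sets
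\begin{equation*}
 \emptyset\ne Z^0_s\subset Z_s^1\subset\ldots\subset Z_s^{d-1}=Z_s\subset
 Z_s^d=\R^d
\end{equation*}
with these properties. The sets $Z^0_s$ are finite, of bounded cardinality. For
$j\ge1$, $Z^j_s\setminus Z_s^{j-1}$ is empty or is a $j$--dimensional $C^1$
manifold. For each point $q$ of this manifold and each unit tangent vector $e$
at $q$, there exists a vector field $v$ on $\R^d$ whose flow preserves $Z_s$
and which satisfies
\begin{equation*}
 v(q)=e\,,\qquad \Lip v\le C_0/\dist(q,Z_s^{j-1})\,.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0=Z_s$ and $Y_k=Y_{k-1}+[-\delta\rho,\delta\rho]\,e_k$, with
$e_1,\ldots,e_d$ the canonical basis. A line parallel to $e_k$ meets $Y_{k-1}$
in a bounded number of intervals. Hence, $Y_k\setminus Y_{k-1}$ has volume at
most $C\delta\rho^d$ in a ball of radius $\rho$. Since $Y_0$ has volume zero,
part 1 follows.

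Part 2 combines two known results. First, a definable family of closed sets
admits a definable family of stratifications that satisfy Mostowski's Lipschitz
conditions with constants independent of $s$. This is due to Halupczok and Yin
\cite{HY}, the case of a single set being due to Mostowski \cite{Mos} and
Parusi\'nski \cite{Par}. The isolated point ensures that
$Z_s^0\neq\emptyset$. Secondly, under those conditions, a Lipschitz vector
field which is tangent to the strata and is defined on a set between
$Z_s^{j-1}$ and $Z_s^j$ extends to such a field on $Z_s^j$. The Lipschitz
constant is multiplied by a factor determined by $d$ and the constants in the
conditions, see \cite[Section 1]{Mos} and \cite[Section 1]{Par}.

One starts with the field that is $0$ on $Z_s^{j-1}$ and is $e$ at $q$. One
extends it to $Z_s^j,\ldots,Z_s^{d-1}$ in turn, and then to $\R^d$ by
Kirszbraun's theorem. By tangency and uniqueness of integral curves, the flow
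preserves $Z_s^0,Z_s^1,\ldots,Z_s^{d-1}$.
\end{proof}

Let $\cD$ be a countable collection of definable sets which contains the order
relation and the graphs of addition and multiplication, and is closed under
first order definitions without parameters. It is also required that, with each
family as in part 2 of Lemma \ref{l:geom}, $\cD$ contain one choice of the
families $Z^j$. Any finitely many definable sets belong to such a collection,
as is seen by iterating these operations countably many times.

A sequence $s_n\in\R^k$ is called \emph{settled} if every subset of $\R^k$ from
$\cD$ contains $s_n$ either for all large $n$ or for finitely many $n$ only. In
the language of model theory, the types of the $s_n$ converge. Along a settled
sequence, every real function with graph in $\cD$ has a limit in
$[-\infty,\infty]$, because intervals with rational endpoints are in $\cD$.

\begin{lemma}\label{l:settle}
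\begin{enumerate}
\item If $s$ is fixed, $\nu_n>0$ and $\nu_n\to0$, then $(s,\nu_n)$ is settled.
\item Let $s_n$ be settled and let $t_n\in\R^l$ be given for $n$ in an infinite
set $N'$. Then there exists a settled sequence $(s_n,t_n')$, $n\in\N$, such
that $t_n'=t_n$ for infinitely many $n\in N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A definable subset of $\R$ either contains or misses some interval
$(0,\delta)$, which gives part 1. For part 2, a diagonal argument provides an
infinite $N''\subset N'$ along which $(s_n,t_n)$ is settled. Enumerate the
members of $\cD$ that contain $(s_n,t_n)$ for all large $n\in N''$, and let
$D_i$ be the intersection of the first $i$ of them. The projection of $D_i$
belongs to $\cD$ and contains $s_n$ for infinitely many $n$, so it does for all
large $n$. Hence, for large $n\notin N''$ one can pick $t_n'$ with
$(s_n,t_n')\in D_{i(n)}$, where $i(n)\to\infty$. For $n\in N''$, let
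$t_n'=t_n$.
\end{proof}

A system is called \emph{definable} if $a=I$ and $H_n(x,\cdot)=h_i$ for
$x\in A_i(s_n)$. Here $A_1(s),\ldots,A_m(s)$ are families from $\cD$ that
partition $\R^d$, and the sequence $(s_n,\nu_n)$ is settled. The functions
$h_i$ themselves need not be definable.

\begin{lemma}\label{l:main}
For a definable system, $\cS_N(U,\lambda)=\cS_\N(U,\lambda)$ for every infinite
set $N\subset\N$.
\end{lemma}

\begin{proof}
The proof is by induction on $d$. If $d=0$, then $H_n$ does not depend on $n$
for large $n$ and there is nothing to prove. Let $d\ge1$ and
$f\in\cS_N(U,\lambda)$. Let $M$ bound $\abs p$ on $\{h_0\le\lambda+1\}$. The
numbers $\eta$ below are so small that all levels stay under $\lambda+1$.

\emph{Step 1. Cylindrical systems.} Write $x=(t,y)\in\R\times\R^{d-1}$ and
suppose that the $H_n$ do not depend on $t$. Subsolutions can then be mollified
in $t$, as is done for first order equations in \cite{BC}. Let $f_n\to f$,
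$n\in N$, be $(n,\lambda+o(1))$--subsolutions on some $V\Subset U$. Let a bar
denote convolution in $t$ with a fixed mollifier, the domain being reduced
accordingly. By convexity, the $\bar f_n$ are subsolutions of the same levels.
They converge to $\bar f$ along with their first two derivatives in $t$.

Fix $(t_0,y_0)$ and $\eta$, and let $q=\partial_t\bar f(t_0,y_0)$. On a small
ball about $(t_0,y_0)$, $\abs{\partial_t\bar f-q}\le\eta$. So, near $y_0$, the
$\bar f_n(t_0,\cdot)$ are subsolutions of level $\lambda+\Gamma\eta+o(1)$ for
the definable system in $\R^{d-1}$ with the functions $h_i(q,\cdot)$,
$0\le i\le m$. By the induction hypothesis, $\bar f(t_0,\cdot)$ is a uniform
limit near $y_0$ of such subsolutions $g_n$ along all of $\N$. The functions
$g_n(y)+q(t-t_0)$ are subsolutions of the same levels in $\R^d$. For small $r$
and large $n$, they are within $2\eta r$ of $\bar f$ on $B((t_0,y_0),r)$. By
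Lemma \ref{l:piece}, $\bar f$ belongs to $\cS_\N$ at level $\lambda$ on its
domain. Shrinking the support of the mollifier yields
$f\in\cS_\N(U,\lambda)$.

\emph{Step 2. Ordinary points.} In general, it may be assumed that $U$ is
bounded and that $A_1(s)$ contains the exterior of a fixed large ball. Let
$Z_s$ consist of the boundaries of the $A_i(s)$ and of a rational point of that
exterior. Apply Lemma \ref{l:geom} and write $Z_n$ and $Z_n^j$ for the sets
with $s=s_n$. The functions $\dist(x,Z_n^j)\wedge1$ converge at rational
points, hence, locally uniformly. Let $Z^j_\infty$ be the zero set of the
limit. The set $Z^0_\infty$ is finite. It is now shown that
\begin{equation}\label{e:ord}
 f\in\cS_\N(U\setminus Z_\infty^0,\lambda)\,.
\end{equation}
The argument uses only the conclusions of Lemma \ref{l:geom}. These survive
translations and dilations, so \eqref{e:ord} will also hold for rescaled
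systems, with the sets $Z^j_n$ rescaled.

Let $x_0\in U\setminus Z^0_\infty$ and let $j\ge1$ be the least index with
$x_0\in Z^j_\infty$. Choose $q_n\in Z_n^j$ with $q_n\to x_0$, and orthogonal
matrices $O_n$ whose first columns are tangent to $Z_n^j$ at $q_n$. Membership
and tangency are first order conditions. So, by Lemma \ref{l:settle}, the
choice can be made with $(s_n,\nu_n,q_n,O_n)$ settled. The isometries
$x\mapsto q_n+O_nx$ then converge, and using them as coordinates produces
another definable system. One may thus assume that $q_n=x_0=0$ and $O_n=I$.
Since $\dist(0,Z_n^{j-1})$ is bounded away from zero, there exist uniformly
Lipschitz fields $v_n$ with $v_n(0)=e_1$ whose flows preserve $Z_n$.

Let $\Phi_n(t,y)$ be the point reached from $(0,y)$ by following $v_n$ for time
$t$. As
\begin{equation*}
 \Phi_n(t,y)-(t,y)=\int_0^t\bigl(v_n(\Phi_n(\tau,y))-e_1\bigr)\,d\tau\,,
\end{equation*}
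Gronwall's inequality shows that the Lipschitz constant of $\Phi_n-\id$ on
$B(0,4r)$ is $O(r)$, uniformly in $n$. Let $\hat H_n((t,y),p)=H_n((0,y),p)$.
This defines a cylindrical definable system. Both $H_n$ and $\hat H_n$ have
$Q$--thin jump sets, for some $Q$.

Given $\eta$, take $\kappa\le\eta$ from Lemma \ref{l:move}. Take $r$ so small
that $B(0,4r)\Subset U$ and the above Lipschitz constant is at most $\kappa/2$.
Extend $\Phi_n-\id$ from $B(0,4r)$ to $\R^d$ with the same constant. Then
$\Phi_n$ is invertible and $\Lip(\Phi_n^{-1}-\id)\le\kappa$. For almost all
$x\in B(0,4r)$, the point $\Phi_n(x)$ is not in $Z_n$. The integral curve
through it then avoids $Z_n$, whence
$H_n(\Phi_n(x),\cdot)=\hat H_n(x,\cdot)$.

Let $\Phi_n\to\Phi$ locally uniformly along an infinite $N_1\subset N$. By
Lemma \ref{l:move}, $f\circ\Phi\in\cS_{N_1}(B(0,3r),\lambda+\eta)$ for the
cylindrical system. By Step 1, $N_1$ may be replaced with $\N$. Lemma
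\ref{l:move}, applied to $\Phi_n^{-1}$, now gives, for all large $n$,
$(n,\lambda+3\eta)$--subsolutions of the original system on $B(0,r)$ which are
within $o(1)$ of $f\circ\Phi\circ\Phi_n^{-1}$. Since
$\abs{\Phi\circ\Phi_n^{-1}-\id}\le2\kappa r$ on $B(0,r)$, they are eventually
within $(2M+1)\eta r$ of $f$. Lemma \ref{l:piece} yields \eqref{e:ord}.

\emph{Step 3. One scale near an exceptional point.} Let
$x_0\in U\cap Z_\infty^0$ and fix $\eta$. Choose $r_*<1$ so that the closure of
$B(x_0,r_*)$ lies in $U$ and contains no other point of $Z^0_\infty$. Choose
$r<r_*/5$ with $(2M+1)r\le\eta r_*$. Given $\delta>0$ and $K_1>0$, let
\begin{equation*}
 P_n(z,\rho)=
 \begin{cases}
 B(z,\rho)&\text{if }\rho\le K_1\nu_n\,,\\
 \{x\in B(z,\rho):\,\dist(x,Z_n^0)>\delta\rho\}&\text{otherwise.}
 \end{cases}
\end{equation*}
The claim of this step is that the following holds for all large $n$. For every
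$z\in B(x_0,r)$ and $\rho\in[\nu_n,r]$, there exist an
$(n,\lambda+\eta)$--subsolution $w$ on $P_n(z,\rho)$ and an $M$--Lipschitz
function $\phi$ on $B(z,\rho)$ with $\abs{w-\phi}\le\delta\rho$ on
$P_n(z,\rho)$.

Suppose that it fails at $(z_n,\rho_n)$ for infinitely many $n$. By Lemma
\ref{l:settle}, one may assume that $z_n$ and $\rho_n\ge\nu_n$ are defined for
all $n$, that $(s_n,\nu_n,z_n,\rho_n)$ is settled, and that the failure occurs
on an infinite set $N'$. In the coordinates $y=(x-z_n)/\rho_n$, the viscosity
is $\tilde\nu_n=\nu_n/\rho_n$, which converges to some $\tilde\nu\in[0,1]$. Let
tildes mark the other rescaled objects too. For $n\in N$, let $f_n$ be
$(n,\lambda+o(1))$--subsolutions on $B(x_0,5r)$. For large $n\in N$, the
functions
\begin{equation*}
 \tilde f_n(y)=\bigl(f_n(z_n+\rho_ny)-f_n(z_n)\bigr)/\rho_n
\end{equation*}
are $M$--Lipschitz on $B(0,3)$ and are subsolutions of the same levels for the
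rescaled coefficients.

If $\tilde\nu=0$, the rescaled system is definable. Let $\phi$ be a uniform
limit of the $\tilde f_n$ along a subsequence. By \eqref{e:ord},
$\phi\in\cS_\N(B(0,3)\setminus\tilde Z^0_\infty,\lambda)$. For large $n$, the
rescaled set $P_n(z_n,\rho_n)$ lies in
$\{y\in B(0,1):\dist(y,\tilde Z_\infty^0)>\delta/2\}$. This contradicts the
failure on $N'$.

If $\tilde\nu>0$, take $\kappa$ from Lemma \ref{l:move}, with
$(\eta\wedge\delta)/2$ for $\eta$. Fix a finite set of rational points which is
$\kappa\tilde\nu/4$--dense in $B(0,1)$. For large $n\in N$ and $n'\in N'$, the
Hamiltonians $\tilde H_n$ and $\tilde H_{n'}$ agree at these points, and the
functions $\dist(\cdot,\tilde Z_n)\wedge1$ and
$\dist(\cdot,\tilde Z_{n'})\wedge1$ differ by less than $\kappa\tilde\nu/4$ on
$B(0,1)$. If $y\in B(0,1)$ and $\dist(y,\tilde Z_n)>\kappa\tilde\nu_n$, then
$B(y,\kappa\tilde\nu/2)$ misses both jump sets, so that
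$\tilde H_n(y,\cdot)=\tilde H_{n'}(y,\cdot)$. Lemma \ref{l:move}, with
$\Phi=\id$ and $a=(\tilde\nu_{n'}/\tilde\nu_n)I$, converts $\tilde f_n$ into an
$(n',\lambda+\eta)$--subsolution on the whole of $B(0,1)$ which is within
$\delta$ of $\tilde f_n$. This again is a contradiction.

\emph{Step 4. Joining the scales.} Let $K\ge3$ and $\rho\ge K\nu_n$. Let $w$
and $w'$ be $(n,\lambda+\eta)$--subsolutions on the shell
$\{\rho/K<\abs{x-z}<\rho\}$ such that
\begin{equation}\label{e:shell}
 \abs{w(x)-w'(x)}\le(2M+2)\abs{x-z}\,.
\end{equation}
Let $\chi(x)=\chi_0(\ln(\rho/\abs{x-z})/\ln K)$, where $\chi_0$ is a fixed
smooth function with values in $[0,1]$ which equals $0$ near $0$ and equals $1$
near $1$. Then
$\abs{x-z}\abs{\nabla\chi}+\abs{x-z}^2\abs{D^2\chi}\le C/\ln K$. By convexity,
\eqref{e:shell} and the inequality $\nu_n\le\abs{x-z}$, the function
\begin{equation}\label{e:join}
 \chi w+(1-\chi)w'
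\end{equation}
is a subsolution of level $\lambda+\eta+C/\ln K$. Fix $K$ with
$C/\ln K\le\eta$.

Let $m_0$ bound the cardinalities of the $Z^0_n$. Let $K_1=K^{4m_0^2+5}$ and
$\delta=1/(2KK_1)$. For large $n$, the sets $\Sigma_n=Z_n^0\cap B(x_0,r_*)$ are
nonempty, and they shrink to $x_0$. From the numbers $\rho=rK^{-4i}\ge K\nu_n$,
$i=0,1,\ldots$, discard those for which $[\rho/K^2,K\rho]$ contains a distance
between two points of $\Sigma_n$. These intervals being disjoint, at most
$m_0^2$ numbers are discarded. For large $n$, the remaining numbers
$\rho_0<\ldots<\rho_l$ satisfy
\begin{equation*}
 \rho_l=r\,,\qquad K\nu_n\le\rho_0\le K_1\nu_n\,,\qquad
 K^4\le\rho_k/\rho_{k-1}\le K_1\,.
\end{equation*}

For each $k$, the set $\Sigma_n$ splits into clusters of diameter less than
$\rho_k/K^2$ which are more than $K\rho_k$ apart. Pick a point $z$ in each
cluster. Call $B(z,\rho_k)$ a ball of rank $k$, the closure of $B(z,\rho_k/K)$
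its core, and the rest of the ball its shell. Balls of the same rank are
disjoint, and there is one ball of rank $l$. A ball of rank $k-1$ lies in the
core of a unique ball of rank $k$, its parent. A point of a ball of rank
$k\ge1$ which is outside the cores of rank $k-1$ is at a distance greater than
$\rho_{k-1}/(2K)\ge\delta\rho_k$ from $Z^0_n$.

Step 3 therefore assigns a pair $(w,\phi)$ to each ball, with $w$ defined on
the ball less the cores of its children. By \eqref{e:ord}, there is also an
$(n,\lambda+\eta)$--subsolution $w_*$ on $\{r/(2K)<\abs{x-x_0}<r_*\}$ within
$r/K$ of $f$. The pair $(w_*,f)$ serves as the parent pair of the ball of rank
$l$. Going down the ranks, add a constant to each pair so that its $\phi$
agrees, at the centre of the ball, with that of the parent. On the shell of a
ball of rank $k$, both its $w$ and the parent's $w$ are within $\rho_k/K$ of
the respective functions $\phi$, so \eqref{e:shell} holds.

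Define $F$ on $B(x_0,r_*)$ as follows. It equals $w_*$ outside the ball of rank
$l$. On each shell it is given by \eqref{e:join}, with $w$ belonging to the
ball and $w'$ to its parent. On each core less the children, it equals the $w$
of that ball. The shells being disjoint, the errors do not accumulate, and $F$
is an $(n,\lambda+2\eta)$--subsolution. Both $F$ and $f$ are $M$--Lipschitz, so
$\abs{F-f}\le(2M+1)r\le\eta r_*$.

The hypothesis of Lemma \ref{l:piece}, with $N=\N$, thus holds at $x_0$. It
holds at the points of $U\setminus Z^0_\infty$ by \eqref{e:ord}. Hence,
$f\in\cS_\N(U,\lambda)$.
\end{proof}

Two more lemmas connect definable systems with equation \eqref{hj}. Call $f$
\emph{$(M,\nu)$--regular} if $\abs{\nabla f}\le M$, its second derivatives are
locally integrable, and $\nu\abs{D^2f}$, extended by zero, has average at most
$M$ over each ball of radius $\nu$.

\begin{lemma}\label{l:freeze}
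Let $a(0)=I$ and $\eta<1/4$. Let $H^0(x,\cdot)$ take finitely many values, all
convex, on definable sets. Let $\Phi(0)=0$, and let the Lipschitz constant of
$\Phi-\id$ on $B(0,r)$ tend to $0$ with $r$. Suppose that
$\abs{H(x,p)-H^0(\Phi(x),p)}\le\eta$ for almost all $x$ near $0$ and all
$\abs p\le M+1$. Then there exists $r>0$ such that the following holds for open
sets $V\Subset U\subset B(0,r)$, all $\lambda$ and all small $\nu$.
\begin{enumerate}
\item If $f$ is $(M,\nu)$--regular and
$-\nu a:D^2f+H(\cdot,\nabla f)\le\lambda$ a.e.\ on $U$, then some
$f'\in C^2(\Phi(V))$ satisfies $\abs{f'-f\circ\Phi^{-1}}\le\nu$,
$\abs{\nabla f'}\le M+\eta$ and
$-\nu\Delta f'+H^0(\cdot,\nabla f')\le\lambda+2\eta$ a.e.
\item If $\abs{\nabla f}\le M+1/2$ and
$-\nu\Delta f+H^0(\cdot,\nabla f)\le\lambda$ on $\Phi(U)$ in the sense of
distributions, then some $f'\in C^2(V)$ satisfies $\abs{f'-f\circ\Phi}\le\nu$,
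$\abs{\nabla f'}\le M+1$ and
$-\nu a:D^2f'+H(\cdot,\nabla f')\le\lambda+2\eta$ a.e.
\end{enumerate}
\end{lemma}

\begin{proof}
Modify $H^0$ for $\abs p>M+1$ to make it Lipschitz and convex in $p$. Extend
$\Phi-\id$ from $B(0,r)$ to $\R^d$ with the same Lipschitz constant. Both $H^0$
and $H^0(\Phi(\cdot),\cdot)$ have $Q$--thin jump sets, with $Q$ independent of
small $r$. Apply Lemma \ref{l:move} with $h_0(p)=\abs p$ plus a suitable
constant. For part 1, use the map $\Phi^{-1}$, the identity matrix and
$\xi=\nu\abs{(a-I):D^2f}$, whose averages are small with $r$. For part 2, use
the map $\Phi$, the matrix $a$ and $\xi=0$.
\end{proof}

For $g\in C_b^2$, the function
\begin{equation}\label{e:log}
 u^\eps(t,x)=-\eps\ln E_x\,e^{-g(X^\eps(t))/\eps}
\end{equation}
solves \eqref{hj} with
\begin{equation}\label{e:quad}
 H(x,p)=\tfrac12\,p\cdot a(x)p-b(x)\cdot p\,,
\end{equation}
by the backward Kolmogorov equation. The next lemma is proved in the appendix.

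\begin{lemma}\label{l:bound}
Let $u^\eps$ be as in Theorem \ref{t:hj} or as in \eqref{e:log}. There exists
$M$, which depends on $g$ only through a bound on $\abs{\nabla g}$, such that,
for all small $\eps$, $\abs{\partial_tu^\eps}\le M$ and $u^\eps(t,\cdot)$ is
$(M,\eps/2)$--regular for almost all $t$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:hj}]
By Lemma \ref{l:bound}, the $u^\eps$ are locally relatively compact as
$\eps\to0$. Let $u$ and $u'$ be two limit points. Take $\eps_n\to0$ such that
$u^n=u^{\eps_n}$ converges to $u$ along a set $N$ and to $u'$ along another
set. Let $\nu_n=\eps_n/2$. By symmetry, it suffices to prove that $u\le u'$.

Let $\bar u^n(t,x)=\int u^n(t+s,x)\varrho(s)\,ds$, where $\varrho$ is a smooth
probability density supported in $(0,\gamma)$, and define $\bar u$ likewise.
Fix $t$ and let $k=-\partial_t\bar u(t,\cdot)$, which is continuous. The
functions $\bar u^n(t,\cdot)$ are $(M,\nu_n)$--regular. By convexity, locally
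uniformly along $N$,
\begin{equation}\label{e:stat}
 -\nu_n\,a:D^2\bar u^n+H(x,\nabla\bar u^n)-k(x)\le o(1)\,.
\end{equation}
It is claimed that $\bar u(t,\cdot)\in\cS_\N(\R^d,0)$ for the system with
matrix $a$, Hamiltonian $H-k$ and $h_0(p)=\abs p-M'$, where $M'$ is large.

Fix $x_0$ and $\eta<1/4$. After an affine change of variables, $x_0=0$ and
$a(0)=I$. This changes $M$ by a factor which is bounded uniformly in $x_0$.
Since $H$ is tame and $k$ is continuous, there exist $H^0$ and $\Phi$ as in
Lemma \ref{l:freeze} for $H-k$. (One composes the diffeomorphism with an affine
map to have $\Phi(0)=0$ and $D\Phi(0)=I$.) By part 1 of Lemma \ref{l:settle},
$H^0$ and $\abs p-M$ form a definable system, for a suitable $\cD$. By
\eqref{e:stat} and part 1 of Lemma \ref{l:freeze},
$\bar u(t,\Phi^{-1}(\cdot))$ belongs to $\cS_N$ for this system, at level
$2\eta$, near $0$. By Lemma \ref{l:main}, it belongs to $\cS_\N$. Part 2 of
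Lemma \ref{l:freeze} then shows that $\bar u(t,\cdot)$ is, near $x_0$, a
uniform limit along $\N$ of $(n,5\eta)$--subsolutions for $H-k$. The claim
follows by Lemma \ref{l:piece}.

Fix $T$ and $\eta$, and take $R\ge2MT/\eta$. Cut $[0,T]$ into pieces of length
$\tau$ by points $t_i$. Let $f_{n,i}\to\bar u(t_i,\cdot)$ be the
$(n,o(1))$--subsolutions on $B(0,R+1)$ provided by the claim. Let $F_n(t,x)$ be
affine in $t$ on each piece, with $F_n(t_i,\cdot)=f_{n,i}$. Since
$\partial_t^2\bar u$ is bounded,
$\partial_tF_n=\partial_t\bar u+O(\tau)+o(1)$. By convexity, for small $\tau$
and all large $n$,
\begin{equation*}
 \partial_tF_n-\nu_n\,a:D^2F_n+H(x,\nabla F_n)\le\eta\ \text{ a.e.}\,,\qquad
 \abs{F_n-\bar u}\le\eta\,.
\end{equation*}
Hence, for $C$ depending only on $a$ and $H$, the function
\begin{equation*}
 F_n-\eta\bigl(1+\sqrt{1+\abs x^2}+Ct\bigr)-M\gamma
\end{equation*}
is a subsolution of the equation in \eqref{hj}. It does not exceed $u^n$ when
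$t=0$ or $\abs x=R$. By the maximum principle, it does not exceed $u^n$ on
$[0,T]\times B(0,R)$. Passing to the limit along the set on which $u^n\to u'$,
and then letting $\eta\to0$ and $\gamma\to0$, yields $u\le u'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ldp}]
By Lemma \ref{l:bound}, the functions \eqref{e:log} also solve \eqref{hj} with
\eqref{e:quad} replaced by $\inf_{\abs q\le M}(H(x,q)+\Gamma\abs{p-q})$,
provided $\Gamma$ is large and $\eps$ is small. This Hamiltonian satisfies the
hypotheses of Theorem \ref{t:hj}. So, the functions \eqref{e:log} converge
locally uniformly. Denote the limit by $V_tg(x)$.

The coefficients being bounded, the $X^\eps$ are exponentially tight. Thus,
every sequence $\eps\to0$ has a subsequence along which an LDP holds, see
\cite[Chapters 3 and 4]{FK}, and it remains to identify the LD limit points. If
$J$ is the deviation function of an LD limit point of $X^\eps(t)$, then
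$V_tg(x)=\inf(J+g)$ by Varadhan's lemma. As $J$ is lower semicontinuous, $J(y)$
equals
\begin{equation*}
 S_t(x,y)=\sup_{g\in C_b^2}\bigl(V_tg(x)-g(y)\bigr)\,.
\end{equation*}
Hence, $X^\eps(t)$ obeys the LDP with $S_t(x,\cdot)$ whenever the initial
points converge to $x$.

This uniformity allows one to pass to the limit in the Markov property, as in
\cite[Lemma 2.5]{Puh}. Let $0=t_0<\ldots<t_k$ and let $F$ be bounded and
continuous. Conditioning at times $t_{k-1},\ldots,t_1$ in turn and applying
Varadhan's lemma each time gives, with $x_0=x$,
\begin{equation*}
 -\eps\ln E\,e^{-F(X^\eps(t_1),\ldots,X^\eps(t_k))/\eps}\to
 \inf_{x_1,\ldots,x_k}\Bigl(F(x_1,\ldots,x_k)
 +\sum_{i=1}^kS_{t_i-t_{i-1}}(x_{i-1},x_i)\Bigr).
\end{equation*}
A deviation function on $C([0,T],\R^d)$ is the supremum of its
finite-dimensional contractions. So, every LD limit point is infinite unless
$\varphi(0)=x$, and otherwise has the value $m(T)$ at $\varphi$, where
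\begin{equation*}
 m(t)=\sup_{0=t_0<\ldots<t_k=t}\ \sum_{i=1}^k
 S_{t_i-t_{i-1}}(\varphi(t_{i-1}),\varphi(t_i))\,.
\end{equation*}
This proves the LDP. The integral representation is obtained next.

By contraction, $S_{t+s}(x,z)\le S_t(x,y)+S_s(y,z)$. Also,
\begin{equation}\label{e:gauss}
 c\,\abs{y-x}^2/t-Ct\le S_t(x,y)\le C\,\abs{y-x}^2/t+Ct\,.
\end{equation}
The lower bound follows from the exponential martingale inequality, and the
upper one from a Girsanov change to the constant drift $(y-x)/t$. Consequently,
if $\abs{y-x-hv}\le\delta h$ and $\abs{y'-x-(1+\delta)hv}\le\delta h$, then
\begin{equation}\label{e:stab}
 S_{(1+\delta)h}(x,y')\le S_h(x,y)+C(1+\abs v^2)\,\delta h\,.
\end{equation}
Define
\begin{equation}\label{e:L}
 L(x,v)=\liminf_{h\downarrow0}\,S_h(x,x+hv)/h\,.
\end{equation}
By \eqref{e:stab}, rational $h$ suffice here, so $L$ is Borel. By
\eqref{e:gauss}, both $m(T)$ and $I_x(\varphi)$ are infinite unless $\varphi$
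is absolutely continuous with $\dot\varphi\in L^2$. For such $\varphi$,
\eqref{e:stab} shows that, wherever $\dot\varphi(t)$ exists,
\begin{equation*}
 \liminf_{h\downarrow0}\,S_h(\varphi(t),\varphi(t+h))/h
 =L(\varphi(t),\dot\varphi(t))\,.
\end{equation*}
Since $m(t+h)\ge m(t)+S_h(\varphi(t),\varphi(t+h))$, the function $m$ is
nondecreasing and $m(T)\ge\int_0^T\dot m\,dt\ge I_x(\varphi)$.

Conversely, fix $s$ and let $\ell(t)=S_{t-s}(\varphi(s),\varphi(t))$ for $t>s$,
with $\ell(s)=0$. Then
\begin{equation*}
 \ell(t+h)-\ell(t)\le S_h(\varphi(t),\varphi(t+h))
 \le C\int_t^{t+h}(1+\abs{\dot\varphi}^2)\,.
\end{equation*}
So, $\ell$ is the sum of an absolutely continuous function and a nonincreasing
one, and $\dot\ell\le L(\varphi,\dot\varphi)$ a.e. It follows that
$\ell(t)\le\int_s^tL(\varphi,\dot\varphi)$, whence $m(T)\le I_x(\varphi)$.
\end{proof}

\section{The local deviation function. A drift with no LDP}\label{s:local}

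Let $b=b_i$ on $A_i$, where the $b_i$ are continuous on $\R^d$ and the $A_i$
form a finite definable partition. Fix an open ball $O$. Apply Lemma
\ref{l:geom} to the set $Z$ which consists of the boundaries of the $A_i\cap O$
and of a point outside the closure of $O$. For
$x\in O\cap(Z^j\setminus Z^{j-1})$, let $T_x$ denote the tangent space of $Z^j$
at $x$, with $T_x=\{0\}$ for $x\in Z^0$.

An absolutely continuous trajectory in $O$ satisfies
$\dot\varphi(t)\in T_{\varphi(t)}$ a.e., because the set of times spent in a
given stratum has at most countably many isolated points. It is therefore
enough to know $L(x,v)$ for $v\in T_x$.

Fix $x\in O$. Let $\pi$ be the orthogonal projection on $T_x^\perp$, let
$\beta(z)=b_i(x)$ when $x+\pi z\in A_i$, and let
\begin{equation*}
 \mathcal A^\eps=\frac\eps2\,a(x):D_z^2+\beta(z)\cdot\nabla_z\,.
\end{equation*}
For $p\in\R^d$, let $\lambda_{r,\eps}(p)$ be the infimum of those $\lambda$ for
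which there exists a positive function $\psi\in W^{2,d}_{\mathrm{loc}}$ on
$T_x+B(0,r)$, invariant under translations by $T_x$, such that
\begin{equation*}
 \eps\mathcal A^\eps\bigl(e^{p\cdot z/\eps}\psi\bigr)\le
 \lambda\,e^{p\cdot z/\eps}\psi\quad\text{a.e.}
\end{equation*}
This is the principal Dirichlet eigenvalue of an elliptic operator in the ball
of radius $r$ in $T_x^\perp$, see Berestycki et al.\ \cite{BNV}, where the
opposite sign convention is used. It is nondecreasing in $r$. Define
\begin{equation*}
 \Lambda(x,p)=\lim_{r\downarrow0}\,\liminf_{\eps\downarrow0}\,
 \lambda_{r,\eps}(p)\,.
\end{equation*}

\begin{theorem}\label{t:local}
For $x\in O$ and $v\in T_x$, the function in \eqref{e:L} is given by
\begin{equation*}
 L(x,v)=\sup_{p\in\R^d}\bigl(p\cdot v-\Lambda(x,p)\bigr)\,.
\end{equation*}
\end{theorem}

\begin{proof}
Take vector fields from Lemma \ref{l:geom} whose values at $x$ form an
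orthonormal basis $e_1,\ldots,e_j$ of $T=T_x$. For $y\in T^\perp$, let
$\Theta(\sum_it_ie_i+y)$ be the point obtained from $x+y$ by following these
fields in turn for times $t_1,\ldots,t_j$. As in Step 2 of the proof of Lemma
\ref{l:main}, the Lipschitz constant of $\Theta-\id$ on $B(0,r)$ is $O(r)$.
Also, $\Theta(z)$ and $x+\pi z$ lie in the same $A_i$ for almost all small $z$.

The assertion is unaffected by affine changes of variables, so assume that
$x=0$ and $a(0)=I$. Let $\Phi=\Theta^{-1}$ and
$H^0(z,p)=\abs p^2/2-\beta(z)\cdot p$. Then Lemma \ref{l:freeze} applies to the
Hamiltonian \eqref{e:quad} for all $M$ and all small $\eta$.

Let $\lambda>\Lambda(0,p)$. There exist $r_0$ and $\eps_n\to0$ with
$\lambda_{r_0,\eps_n}(p)\le\lambda$. These eigenvalues are bounded below, as is
seen by comparing with the ball of radius $\eps_n$ and rescaling. Let $\psi_n$
be the principal eigenfunctions, with $\psi_n(0)=1$, and let
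$f_n(z)=-p\cdot z-\eps_n\ln\psi_n(z)$. Then
\begin{equation*}
 -\frac{\eps_n}2\,\Delta f_n+H^0(z,\nabla f_n)\le\lambda\,,\qquad
 f_n(hv)=-h\,p\cdot v\,.
\end{equation*}
By Harnack's inequality, as in the appendix, the $\nabla f_n$ are uniformly
bounded near $0$. Part 2 of Lemma \ref{l:freeze} supplies functions $f_n'$ on a
fixed ball $V$ about $0$. By It\^o's formula,
$\exp\bigl(-(f_n'(X^{\eps_n}(t))+(\lambda+2\eta)t)/\eps_n\bigr)$ is a
supermartingale until the exit time $\tau$ from $V$. Hence, as $h\to0$,
\begin{equation*}
 \limsup_{n\to\infty}\eps_n\ln
 P_0\bigl(\abs{X^{\eps_n}(h)-hv}<h^2,\ \tau>h\bigr)
 \le-h(p\cdot v-\lambda-2\eta)+o(h)\,.
\end{equation*}
The corresponding limit for $P_0(\tau\le h)$ is at most $-c/h$ for small $h$.
The LD lower bound for $X^\eps(h)$ now gives
$L(0,v)\ge p\cdot v-\lambda-2\eta$. Thus, $L(0,v)$ is at least the supremum.

For the reverse inequality, let $L_0=L(0,v)$ and $\eta>0$. By \eqref{e:stab},
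there exists $\delta>0$ such that $S_h(0,y)\ge(L_0-\eta)h$ for all small $h$
and $\abs{y-hv}\le\delta h$. Take a nonnegative $g\in C_b^2$ with $g(hv)=0$,
$g\ge L_0h$ off $B(hv,\delta h)$, and $\abs{\nabla g}\le2L_0/\delta$. Then
$u(t,\cdot)=V_tg$ satisfies
\begin{equation*}
 u(h,0)-u(0,hv)\ge(L_0-\eta)h\,.
\end{equation*}
Neither the constant $M$ of Lemma \ref{l:bound} nor the radius $r$ of Lemma
\ref{l:freeze} depends on $h$. Fix $h$ so small that $h\abs v<r/4$ and
$M\abs{\Theta(hv)-hv}\le\eta h$.

Let $\bar u$ be the mollification in time from the proof of Theorem \ref{t:hj},
with parameter $\gamma$, and let $w(t,z)=\bar u(t,\Theta(z))$. Let $\hat w$ be
the mollification of $w$ along $T$ with radius $\gamma'$. Take $\gamma$ and
then $\gamma'$ so small that
$\hat w(h,0)-\hat w(0,hv)\ge(L_0-3\eta)h$ and that $\partial_tw(t,\cdot)$
oscillates by at most $\eta$ on balls of radius $3\gamma'$. Apply the mean
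value theorem to $\hat w(t,(h-t)v)$. It gives $t_0$ and $z_0\in T$ such that
$\lambda=-\partial_t\hat w(t_0,z_0)$ and $p=-\nabla_T\hat w(t_0,z_0)$ satisfy
\begin{equation*}
 p\cdot v-\lambda\ge L_0-3\eta\,.
\end{equation*}

By \eqref{e:stat} and part 1 of Lemma \ref{l:freeze}, $w(t_0,\cdot)$ is a
uniform limit on $B(z_0,2\gamma')$ of subsolutions for $H^0$ of level
$\lambda+3\eta+o(1)$, with bounded gradients. Mollify them along $T$ and
restrict them to $z_0+T^\perp$, as in Step 1 of the proof of Lemma
\ref{l:main}. This produces $T$--invariant functions $g_n$ on a fixed
neighbourhood $T+B(0,r')$ of $T$ such that $g_n(z)-p\cdot z$ is a subsolution
of level $\lambda+4\eta$. Taking $\psi=e^{-g_n/\eps_n}$ shows that
$\Lambda(0,p)\le\lambda+4\eta$. So, $p\cdot v-\Lambda(0,p)\ge L_0-7\eta$.
\end{proof}

\begin{remark}
Off $Z$, one has $T_x=\R^d$ and $\Lambda(x,p)=p\cdot a(x)p/2+b(x)\cdot p$,
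which gives the Freidlin--Wentzell integrand. If $\beta$ is invariant under
dilations, then $\lambda_{r,\eps}=\lambda_{r/\eps,1}$. In that case
$\Lambda(x,p)$ is a generalised principal eigenvalue on the whole of
$T_x^\perp$, in analogy with the convergence parameters in \cite{Ign}. At a
cusp there is no such reduction to a single operator.
\end{remark}

The following example shows that tameness cannot be dropped from Theorem
\ref{t:ldp}, even at one point. Let $d=2$ and $a=I$, and let $\mathcal L^\eps$
denote the generator of $X^\eps$. Let $\chi$ be smooth, compactly supported in
$B(0,1)$ and equal to $1$ on $B(0,1/2)$. Fix $R>1$ so large that
\begin{equation*}
 \omega(y)=\chi(y)\bigl(\abs{y-Re_1}-R+y_1\bigr)
\end{equation*}
satisfies $\abs{\nabla\omega}\le1/2$. For $k\ge1$, let $r_k=2^{-k^2}$ and
$z_k=2r_ke_2$, so that the balls $B(z_k,r_k)$ are disjoint. Define
\begin{equation*}
 w(x)=-x_1+\sum_{k\ge1}r_k\,\omega\Bigl(\frac{x-z_k}{r_k}\Bigr)\,,\qquad
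 b=-\frac12\Bigl(1+\frac1{\abs{\nabla w}^2}\Bigr)\nabla w\,,
\end{equation*}
with $b(0)=e_1$. The drift is bounded and is smooth off the origin. There,
$\abs{\nabla w}^2/2+b\cdot\nabla w=-1/2$.

First, let $\eps=\sqrt{r_kr_{k+1}}$, and define $w_k$ like $w$ but with the sum
stopped at $k$. Then
\begin{equation*}
 \frac\eps2\,\Delta w_k+\frac12\abs{\nabla w_k}^2+b\cdot\nabla w_k\le
 -\frac12+\frac{C\eps}{r_k}+C\,\mathbf 1_{B(0,3r_{k+1})}\,.
\end{equation*}
Let $\zeta_k$ be smooth, with values in $[0,C]$, equal to $C$ on
$B(0,3r_{k+1}/\eps)$ and supported in $B(0,4r_{k+1}/\eps)$. As in
\eqref{e:corr}, $c_k=(1-\Delta)^{-1}\zeta_k$ and $\nabla c_k$ tend to zero
uniformly. So, $w_k'(x)=w_k(x)+2\eps c_k(x/\eps)$ satisfies
$\eps\mathcal L^\eps e^{w_k'/\eps}\le(-1/2+o(1))e^{w_k'/\eps}$. Since
$\abs{w_k'(x)}\le2\abs x+o(1)$, it follows that, along this sequence and for
all $\delta>0$,
\begin{equation}\label{e:one}
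 \limsup\,\eps\ln P_0(\abs{X^\eps(1)}\le\delta)\le-\tfrac12+2\delta\,.
\end{equation}

Next, let $\eps=\gamma r_k$ with $\gamma$ fixed. On $D_k=B(z_k,r_k/2)$, one has
$\abs{\nabla w}=1$, $b=-\nabla w$ and $\Delta w\ge1/(2Rr_k)$. Let $\psi$ be the
positive Dirichlet eigenfunction of the Laplacian on $D_k$, so that
$\Delta\psi=-\mu r_k^{-2}\psi$ for an absolute constant $\mu$. Then, on $D_k$,
\begin{equation*}
 \eps\mathcal L^\eps\bigl(e^{w/\eps}\psi\bigr)\ge
 \bigl(-\tfrac12+c_0\bigr)e^{w/\eps}\psi\,,\qquad
 c_0=\frac\gamma{4R}-\frac{\mu\gamma^2}2\,.
\end{equation*}
Fix $\gamma$ so small that $c_0>0$. The oscillation of $w/\eps$ on $D_k$ is
bounded in $k$. By It\^o's formula, the process started in $B(z_k,r_k/4)$ stays
in $D_k$ for a unit of time with probability at least $ce^{-(1/2-c_0)/\eps}$.
By scaling and Girsanov's theorem, the process started at $0$ is in
$B(z_k,r_k/4)$ at time $\eps$ with probability bounded away from zero. Hence,
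along this sequence and for all $\delta>0$,
\begin{equation}\label{e:two}
 \liminf\,\eps\ln P_0(\abs{X^\eps(1)}<\delta)\ge-\tfrac12+c_0\,.
\end{equation}
If $X^\eps(1)$ obeyed an LDP with deviation function $J$, then \eqref{e:one}
would give $J(0)\ge1/2$, whereas \eqref{e:two} would give $J(0)\le1/2-c_0$. So,
neither $X^\eps(1)$ nor $X^\eps$ obeys an LDP.

\appendix
\section{Proof of Lemma \ref{l:bound}}

Let $\eps$ be so small that $\eps\abs{D^2g}\le1$. Then $g-Ct$ and $g+Ct$ are a
subsolution and a supersolution of \eqref{hj}, with $C$ determined by the bound
on $\abs{\nabla g}$. Hence, $\abs{u^\eps(t,\cdot)-g}\le Ct$. Comparing $u^\eps$
with its time shifts yields $\abs{\partial_tu^\eps}\le C$. For almost all $t$,
the function $w(z)=u^\eps(t,\eps z)/\eps$ therefore satisfies
\begin{equation}\label{e:ell}
 \bigl|-\tfrac12\,a(\eps z):D^2w+H(\eps z,\nabla w)\bigr|\le C\quad\text{a.e.}
\end{equation}
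It suffices to bound $K=\sup\abs{\nabla w}$. The bound on the second
derivatives then follows from the interior $W^{2,q}$ estimate, see Gilbarg and
Trudinger \cite[Theorem 9.11]{GT}, whose constant is uniform in $\eps\le1$.

If $H$ is given by \eqref{e:quad}, then $v=e^{-w}$ is a positive solution of a
linear uniformly elliptic equation with bounded coefficients. Harnack's
inequality \cite[Corollary 9.25]{GT} and the interior estimate with $q>d$ give
$\abs{\nabla v}\le Cv$, i.e., $K\le C$.

In the setting of Theorem \ref{t:hj}, $K$ is finite, and one may assume that
$K\ge1$. By \eqref{e:ell} and the interior estimate, the $L^q$ norm of $D^2w$
over each unit ball is at most $CK$. Choose $z_0$ with
$\abs{\nabla w(z_0)}\ge K/2$. By Morrey's inequality,
$\int_{B(z_0,1)}\abs{\nabla w}\ge cK$.

Let $\zeta(z)=\exp(-\gamma\sqrt{1+\abs{z-z_0}^2})$, so that
$\abs{\nabla\zeta}\le\gamma\zeta$. By \eqref{e:ell} and the lower bound on $H$,
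$c\abs{\nabla w}\le C+a(\eps z):D^2w/2$. Multiply by $\zeta$, replace
$a(\eps z)$ with $a(\eps z_0)$, and integrate by parts. This gives
\begin{equation*}
 c\int\abs{\nabla w}\zeta\le C\int\zeta+C\gamma\int\abs{\nabla w}\zeta
 +C\int\abs{a(\eps z)-a(\eps z_0)}\,\abs{D^2w}\,\zeta\,.
\end{equation*}
Fix $\gamma$ with $C\gamma\le c/2$. As $a$ is bounded and uniformly continuous,
the last integral is at most $o(1)K$ as $\eps\to0$, uniformly in $z_0$. Thus,
$cK\le C+o(1)K$, which bounds $K$ for small $\eps$. \qed

\begin{thebibliography}{99}

\bibitem{BBCI} G. Barles, A. Briani, E. Chasseigne and C. Imbert. Flux-limited
and classical viscosity solutions for regional control problems. \emph{ESAIM
Control Optim. Calc. Var.}, 24:1881--1906, 2018.

\bibitem{BC} G. Barles and E. Chasseigne. \emph{On Modern Approaches of
Hamilton--Jacobi Equations and Control Problems with Discontinuities}.
Birkh\"auser, 2024.

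\bibitem{BNV} H. Berestycki, L. Nirenberg and S.R.S. Varadhan. The principal
eigenvalue and maximum principle for second-order elliptic operators in general
domains. \emph{Comm. Pure Appl. Math.}, 47:47--92, 1994.

\bibitem{BDE} M. Bou\'e, P. Dupuis and R.S. Ellis. Large deviations for small
noise diffusions with discontinuous statistics. \emph{Probab. Theory Related
Fields}, 116:125--149, 2000.

\bibitem{CS} T.-S. Chiang and S.-J. Sheu. Large deviation of diffusion
processes with discontinuous drift and their occupation times. \emph{Ann.
Probab.}, 28:140--165, 2000.

\bibitem{DM} L. van den Dries and C. Miller. Geometric categories and o-minimal
structures. \emph{Duke Math. J.}, 84:497--540, 1996.

\bibitem{DE} P. Dupuis and R.S. Ellis. The large deviation principle for a
general class of queueing systems. I. \emph{Trans. Amer. Math. Soc.},
347:2689--2751, 1995.

\bibitem{DEW} P. Dupuis, R.S. Ellis and A. Weiss. Large deviations for Markov
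processes with discontinuous statistics, I: general upper bounds. \emph{Ann.
Probab.}, 19:1280--1297, 1991.

\bibitem{DW} P. Dupuis and H. Wang. Subsolutions of an Isaacs equation and
efficient schemes for importance sampling. \emph{Math. Oper. Res.},
32:723--757, 2007.

\bibitem{FK} J. Feng and T.G. Kurtz. \emph{Large Deviations for Stochastic
Processes}. American Mathematical Society, 2006.

\bibitem{FW} M.I. Freidlin and A.D. Wentzell. \emph{Random Perturbations of
Dynamical Systems}. Springer, 2nd edition, 1998.

\bibitem{GT} D. Gilbarg and N.S. Trudinger. \emph{Elliptic Partial Differential
Equations of Second Order}. Springer, 2nd edition, 1983.

\bibitem{HY} I. Halupczok and Y. Yin. Lipschitz stratifications in
power-bounded o-minimal fields. \emph{J. Eur. Math. Soc.}, 20:2717--2767, 2018.

\bibitem{Ign} I. Ignatiouk-Robert. Large deviations for processes with
discontinuous statistics. \emph{Ann. Probab.}, 33:1479--1508, 2005.

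\bibitem{KL} A.P. Korostelev and S.L. Leonov. Action functional for diffusions
in discontinuous media. \emph{Probab. Theory Related Fields}, 94:317--333,
1993.

\bibitem{KS} A. Kulik and D. Sobolieva. Large deviation principle for
one-dimensional SDEs with discontinuous coefficients. \emph{Mod. Stoch. Theory
Appl.}, 3:145--164, 2016.

\bibitem{Lie} G.M. Lieberman. \emph{Second Order Parabolic Differential
Equations}. World Scientific, 1996.

\bibitem{LS} P.-L. Lions and P. Souganidis. Well-posedness for
multi-dimensional junction problems with Kirchoff-type conditions. \emph{Rend.
Lincei Mat. Appl.}, 28:807--816, 2017.

\bibitem{Mos} T. Mostowski. Lipschitz equisingularity. \emph{Dissertationes
Math.}, 243, 1985.

\bibitem{Par} A. Parusi\'nski. Lipschitz stratification of subanalytic sets.
\emph{Ann. Sci. \'Ecole Norm. Sup.}, 27:661--696, 1994.

\bibitem{Puh} A.A. Puhalskii. On the metastability of a loss network with
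diminishing rates. arXiv:2201.03273, 2022.

\bibitem{SV} D.W. Stroock and S.R.S. Varadhan. \emph{Multidimensional Diffusion
Processes}. Springer, 1979.

\end{thebibliography}

\end{document}
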